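# Gaussian fluctuations and the exact variance of a driven tracer in the symmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the one-dimensional symmetric simple exclusion process, let one particle jump right at rate $p$ and left at rate $1-p$. Its position $X_t$ is known to grow like $\kappa\sqrt t$. We prove a functional central limit theorem for $X_t-\kappa\sqrt t$ on the scale $t^{1/4}$, with convergence of all moments, and we compute the covariance of the limit. The result holds for every bias and all initial densities $\rho_\pm\in(0,1)$ on the two sides of the tracer. The proof represents the tracer as a weighted median of the particles.

## 1. Introduction

### 1.1 The model

Particles occupy sites $\dots<x_{-1}(t)<x_0(t)<x_1(t)<\dots$ of $\mathbb Z$. Each particle $i\ne0$ attempts a jump to each neighbouring site at rate $1/2$. The *tracer* $X_t=x_0(t)$ attempts right jumps at rate $p$ and left jumps at rate $q=1-p$. Jumps onto occupied sites are suppressed. By reflection we assume $p\ge q\ge0$.

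Fix $\rho_\pm\in(0,1)$ and let $X_0=0$. We treat two initial conditions.

* **(B)** The sites of $\pm\mathbb N$ are occupied independently with probability $\rho_\pm$. We set $\chi=1$.
* **(D)** The configuration is deterministic, with $\rho_\pm n+O(1)$ particles in $\pm\{1,\dots,n\}$. We set $\chi=0$.

The classical case is (B) with $\rho_+=\rho_-$, in which a force is switched on in a bath at equilibrium.

### 1.2 Previous results

The unbiased case $p=q$ is well understood. In equilibrium, the central limit theorem is due to Arratia [1] and its functional form to Peligrad and Sethuraman [17]. For results out of equilibrium see Jara and Landim [14], Imamura, Mallick and Sasamoto [13], and, for the current, Erhard, Franco and Xu [7].

For $p\ne q$, the best results I know of are the following.

* Landim, Olla and Volchan [15] proved the law of large numbers $X_t/\sqrt t\to\kappa$, predicted by Burlatsky, Oshanin, Moreau and Reinhardt [4].
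* Landim and Volchan [16] proved a central limit theorem for finite-dimensional distributions in the equilibrium case. This is (B) with $p(1-\rho_+)=q(1-\rho_-)$, where a density step cancels the force and $\kappa=0$. It excludes the classical case.
* In the physics literature, the fluctuations were computed to leading order as the density tends to $1$ [12, 6, 18].
* At general density, Grabsch, Rizkallah, Illien and Bénichou [11] used macroscopic fluctuation theory to obtain the variance to second order in $p-q$. They describe the dependence of the variance on the bias as a problem that had been open for more than 25 years.

We prove the non-equilibrium central limit theorem and determine the variance at every bias and density.

### 1.3 Results

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Put $g_t(x)=t^{-1/2}\varphi(x/\sqrt t)$ and

$$J_\nu(z)=\int_0^\infty v^\nu e^{vz-v^2/2}\,dv,\qquad h(z)=\varphi(z)+z\Phi(z)=\varphi(z)J_1(z).$$

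Define $\kappa$ and $b_\pm$ by

$$b_\pm=\frac{\rho_\pm}{J_1(\mp\kappa)},\qquad p(1-b_+)=q(1-b_-).\tag{1}$$

Since $J_1$ increases strictly from $0$ to $\infty$, there is exactly one solution $\kappa$. Since $J_1(0)=1$, at least one of $b_\pm$ is less than $1$. It follows that $b_\pm\in(0,1)$ if $q>0$. If $q=0$, then $b_+=1$, $\kappa>0$ and $b_-<1$. Put

$$w_+=p,\quad w_-=q,\quad \beta=\frac{p-q}2,\quad a=\frac{pb_++qb_-}2 .$$

By (1), $a+\beta=pb_+$ and $a-\beta=qb_-$. For $\pm(z-\kappa)>0$ define

$$\varrho(z)=\rho_\pm\Big(1\pm\frac{\kappa\,\Phi(\mp z)}{h(\mp\kappa)}\Big),\qquad \sigma^2(z)=w_\pm^2\,\varrho(z)\big(1-\varrho(z)\big).$$

On each side of $\kappa$, the profile $\varrho$ runs monotonically from $b_\pm$ to $\rho_\pm$.

Let $B^\pm$ be Brownian motions and $\mathcal W$ a space-time white noise, all independent. Set

$$\zeta_t=\chi\sum_\pm w_\pm\sqrt{\rho_\pm(1-\rho_\pm)}\int_0^\infty\Phi\Big(\pm\kappa-\frac x{\sqrt t}\Big)dB^\pm_x+\int_0^t\!\!\int_{\mathbb R} g_{t-s}(\kappa\sqrt t-x)\,\sigma\Big(\frac x{\sqrt s}\Big)\mathcal W(ds\,dx).\tag{2}$$

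This process has a continuous version (Proposition 7). Finally, define

$$Kf(t)=2\int_0^\kappa\varphi(v)\,\lambda(v)\,f\big(t\lambda(v)^2\big)\,dv,\qquad \lambda(v)=\frac{\kappa^2-v^2}{\kappa^2+v^2},\tag{3}$$

with $K=0$ if $\kappa=0$.

On bounded measurable functions on any interval $[0,H]$, the norm of $K$ is at most $\theta=2\Phi(|\kappa|)-1<1$. Since $\beta\le a$, the Neumann series defines an operator $\mathcal R=(a-\beta K)^{-1}$ of norm at most $(a-\beta\theta)^{-1}$. It preserves continuity and commutes with dilations of time.

**Theorem 1.** *Under (B) or (D), the processes*

$$Z^T_t=T^{-1/4}\big(X_{Tt}-\kappa\sqrt{Tt}\,\big)$$

*converge in law in $D[0,\infty)$, as $T\to\infty$, to the continuous centred Gaussian process $Z$ that solves*

$$aZ-\beta KZ=-\zeta .$$

*Moreover, $\sup_{T\ge1}\mathbb E\sup_{t\le H}|Z_t^T|^m<\infty$ for all $H,m>0$.*

**Theorem 2.** *For $\omega\in\mathbb R$, let $\nu=\frac12+i\omega$ and*

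$$A(\omega)=a-2\beta\int_0^\kappa\varphi(v)\lambda(v)^{\nu+1}dv,$$

$$\frac{\Psi(\omega)}{\varphi(\kappa)^2}=\frac{\chi}{|\nu|^2}\sum_\pm w_\pm^2\rho_\pm(1-\rho_\pm)|J_\nu(\pm\kappa)|^2+\frac2{|\Gamma(\nu+1)|^2}\int_{\mathbb R}\big|J_\nu(z\wedge\kappa)\,J_\nu(-(z\vee\kappa))\big|^2\sigma^2(z)\,dz .$$

*Then, for $s,t>0$,*

$$\mathbb E Z_sZ_t=\frac{(st)^{1/4}}{2\pi}\int_{\mathbb R}(t/s)^{i\omega/2}\,\frac{\Psi(\omega)}{|A(\omega)|^{2}}\,d\omega .$$

*Consequently $\mathbb EX_t=\kappa\sqrt t+o(t^{1/4})$ and*

$$\lim_{t\to\infty}\frac{\operatorname{Var}X_t}{\sqrt t}=\frac1{2\pi}\int_{\mathbb R}\frac{\Psi(\omega)}{|A(\omega)|^2}\,d\omega\in(0,\infty).$$

**Consistency checks.** These are not used in the proofs.

(i) In case (B) with $\kappa=0$, the process $Z=-\zeta/a$ is a fractional Brownian motion of index $1/4$, and $\mathbb EZ_1^2=\sqrt{2/\pi}\,p(1-\rho_+)/a$. For $p=q$ this is Arratia's constant $\sqrt{2/\pi}\,(1-\rho)/\rho$.

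(ii) Take (B) with $\rho_\pm=\rho$, and put $\alpha=p-q$ and $\gamma=\alpha^2(1-\rho)/\rho$. Then $\kappa\sim\alpha\sqrt{2/\pi}\,(1-\rho)/\rho$ as $\alpha\to0$. The relative corrections to $\mathbb EZ_1^2$ of order $\alpha^2$ are:

* $(2-\pi)\kappa^2-2\gamma$, from the factor $a^{-2}$;
* $\kappa^2\log2/(1-\rho)$, from $K$;
* $\kappa^2/2+(1-\log 2)\kappa^2/(1-\rho)+(3-\sqrt2)\gamma$, from $\mathbb E\zeta_1^2$.

Their sum is $\alpha^2(1-\rho)\big[7-5\rho-\pi((\sqrt2-3)\rho+2)\big]/(\pi\rho^2)$. This agrees with the prediction in [11, eq. (19)].

### 1.4 Method

The starting point is Swanson's treatment of the median of independent Brownian motions [19, Theorem 5.1 and Lemma 6.4]. He encodes a displacement of the median by a signed count of particles. He then bounds the fluctuations of that count by the expected number of particles that actually cross, rather than by the total number of particles.

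Here we count particles ahead of the tracer with weight $p$ and particles behind it with weight $q$. The tracer is a zero of this count, and the count satisfies a closed equation (Lemma 3). Lemma 4 is the analogue of Swanson's crossing estimate.

The new difficulty is that the median acts back on the count. The obvious bound on the nonlinear part of this feedback is as large as the fluctuation itself. Proposition 5 uses the sign of that part to show that it is negligible.

The weights are related to Gärtner's transformation [10]. Lemma 6 is in the spirit of the key estimate of Bertini and Giacomin [2]. Blore, Flynn and Hambly [3] obtain a Gaussian Volterra limit, by other methods, for a different free boundary: a barrier that absorbs independent Brownian particles.

**Conventions.** Constants may depend on $p$, on $\rho_\pm$ and on the constant in (D), but not on $T$. We take $T$ large, write $\|\cdot\|_m$ for the $L^m(\mathbb P)$ norm, and put $y_t=\kappa\sqrt t$.

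## 2. The tracer as a weighted median

### 2.1 An exact equation

Let $\eta$ denote the occupation variables, and define

$$U(x)=p\,\#\{i\ge1:x_i\le x\}-q\,\#\{i\le-1:x_i>x\}-\tfrac12\mathbf 1\{X>x\}.$$

Write $\nabla f(x)=f(x)-f(x-1)$ and $\Delta f(x)=\nabla f(x+1)-\nabla f(x)$. Then

$$U(X)=0,\qquad \nabla U(X)=\tfrac12,\qquad \nabla U(x)=w_\pm\eta(x)\quad\text{for }\pm(x-X)>0.\tag{4}$$

**Lemma 3.** *For every $x\in\mathbb Z$,*

$$dU_t(x)=\tfrac12\Delta U_t(x)\,dt-\tfrac\beta2\,\mathbf 1\{x\in\{X_t-1,X_t\}\}\,dt+dM_t(x).$$

*The $M(x)$ are martingales with jumps of size at most $1$, and no two of them jump simultaneously. Their brackets satisfy $d\langle M(x)\rangle_t=c_t(x)\,dt$ with $0\le c_t(x)\le1$.*

*Proof.* Give the tracer weight $\frac12$. The value $U(x)$ changes only when a particle crosses the bond $(x,x+1)$, which happens at rate at most $1$. It decreases by the particle's weight at a right jump and increases by that weight at a left jump. This gives the assertions about $M$.

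If neither $x$ nor $x+1$ carries the tracer, the drift of $U(x)$ is $\frac12w_\pm(\eta(x+1)-\eta(x))=\frac12\Delta U(x)$. At $x=X$ the drift is

$$-\tfrac12p(1-\eta(X+1))=\tfrac12(\nabla U(X+1)-p)=\tfrac12\Delta U(X)-\tfrac12(p-\tfrac12).$$

At $x=X-1$ it is

$$\tfrac12q(1-\eta(X-1))=\tfrac12(q-\nabla U(X-1))=\tfrac12\Delta U(X-1)-\tfrac12(\tfrac12-q).$$

Finally, $p-\frac12=\frac12-q=\beta$. ∎

Let $S_t$ be the random walk with generator $\frac12\Delta$. Put $P_t(x)=\mathbb P(S_t=x)$ and $\bar P_t(x)=\frac12(P_t(x)+P_t(x+1))$. Since $U$ grows at most linearly, Duhamel's formula gives, for $s\le t$,

$$U_t(x)=(P_{t-s}*U_s)(x)-\beta\int_s^t\bar P_{t-r}(x-X_r)\,dr+\sum_z\int_s^tP_{t-r}(x-z)\,dM_r(z).\tag{5}$$

We use the standard bounds

$$|P_t-g_t|\le Ct^{-3/2}\ \ (t\ge1),\qquad |\partial_tP_t|\le C(1+t)^{-3/2},\qquad \sum_x|\nabla P_t(x)|\le Ct^{-1/2},\tag{6}$$

and $\|S_t\|_m\le C_m(1+\sqrt t)$. Parseval's identity, with $\hat P_t(\vartheta)=e^{-t(1-\cos\vartheta)}$, gives

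$$\int_0^\infty\|P_r(\cdot+x)-P_r\|_{\ell^2}^2\,dr=|x|,\qquad \int_0^\infty\|P_{r+t}-P_r\|_{\ell^2}^2\,dr+\int_0^t\|P_r\|^2_{\ell^2}\,dr\le C\sqrt t.\tag{7}$$

Esseen's $L^1$ bound in the central limit theorem [8] gives, for every $1$-Lipschitz $f$ and all $t$,

$$|P_t*f-g_t*f|\le C\quad\text{on }\mathbb Z.\tag{8}$$

### 2.2 The macroscopic solution

For $z=x/\sqrt t$ with $\pm(z-\kappa)\ge0$, put

$$u(t,x)=w_\pm\int_{y_t}^x\varrho(v/\sqrt t)\,dv=w_\pm\rho_\pm\sqrt t\,\Big(z-\kappa\frac{h(\mp z)}{h(\mp\kappa)}\Big).$$

This function is $1$-Lipschitz in $x$. It vanishes on the curve $x=y_t$ and solves $u_t=\frac12u_{xx}$ off that curve. Its one-sided slopes on the curve are $w_\pm b_\pm=a\pm\beta$. Hence $u_t=\frac12u_{xx}-\beta\delta_{y_t}$ in the sense of distributions. Uniqueness for the heat equation with linear growth gives

$$u(t,x)=F(t,x)-\beta\int_0^tg_{t-s}(x-y_s)\,ds.\tag{9}$$

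Here $F(t,\cdot)=g_t*u_0$, where $u_0(x)=w_\pm\rho_\pm x$ for $\pm x\ge0$. In particular $|F_{xx}(t,x)|\le Ct^{-1/2}$.

Let $k(t,s)=-g_{t-s}'(y_t-y_s)$. The substitution $v=(y_t-y_s)/\sqrt{t-s}$ gives $\sqrt{s/t}=\lambda(v)$ and $k(t,s)\,ds=-2\lambda(v)\varphi(v)\,dv$. Therefore

$$Kf(t)=\int_0^tk(t,s)f(s)\,ds .$$

By the jump relation for single-layer heat potentials [5, Chapter 14], the integral in (9) has one-sided $x$-derivatives $\mp1-\int_0^tk(t,s)\,ds$ at $y_t\pm0$. Hence

$$a=F_x(t,y_t)+\beta\int_0^tk(t,s)\,ds.\tag{10}$$

We also have the explicit formula

$$\sqrt{t-s}\;k(t,s)=\frac{\kappa}{\sqrt{2\pi}\,(\sqrt t+\sqrt s)}\exp\Big(-\frac{\kappa^2}{2}\,\frac{\sqrt t-\sqrt s}{\sqrt t+\sqrt s}\Big).$$

The right side is $O(t^{-1/2})$ and its $t$-derivative is $O(t^{-3/2})$. Thus $|k(t,t-r)|\le C(tr)^{-1/2}$, and

$$|Kf(s)-Kf(s')|\le C\,\big(|s-s'|/t\big)^{1/2}\sup_{[0,t]}|f|\qquad\text{for } s,s'\in[t/2,t].\tag{11}$$

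## 3. Preparing the initial state

To avoid the singularity at time $0$, we compare the system with one that starts at time $t_0=\lceil T^{1/8}\rceil$ close to $u(t_0,\cdot)$.

Let $\Lambda(x)=\int_{y_{t_0}}^x\varrho(v/\sqrt{t_0})\,dv$, which is nondecreasing and $1$-Lipschitz. Place the tracer at $\tilde x_0=\lceil y_{t_0}\rceil$. At every other site $x\in[-t_0,t_0]$, place $\lfloor\Lambda(x)\rfloor-\lfloor\Lambda(x-1)\rfloor\in\{0,1\}$ particles. This defines $\tilde x_i$ for $-n_-\le i\le n_+$, with deterministic $n_\pm\le2t_0$. For $\pm i>n_\pm$, set

$$\tilde x_i=\pm t_0+x_i(0)-x_{\pm n_\pm}(0).$$

In case (B), the renewal property shows that the new occupation variables $\tilde\eta(x)$, $\pm x>t_0$, are independent Bernoulli$(\rho_\pm)$. In case (D), the partial sums of $\tilde\eta(x)-\rho_\pm$ over these sites are bounded. In both cases $D:=\sup_i|\tilde x_i-x_i(0)|$ satisfies

$$D\le t_0+x_{n_+}(0)-x_{-n_-}(0),\qquad \|D\|_m\le C_mt_0.$$

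Drive the two systems by the same Poisson clocks, attached to the labels, with the clocks of the new system delayed by $t_0$. A clock ring acts by $x_i\mapsto\min(x_i+1,x_{i+1}-1)$ or by $x_i\mapsto\max(x_i-1,x_{i-1}+1)$. These maps do not increase the supremum distance between configurations. So

$$\sup_{t\ge0}|\tilde X_{t+t_0}-X_t|\le D.\tag{12}$$

**Until Section 7, the symbols $X,U,M,c$ and the filtration $(\mathcal F_t)$ refer to the new system**, for $t\ge t_0$. For $t<t_0$ we define $X_t=y_t$. We put $Y_t=X_t-y_t$.

In case (B), let

$$W(x)=p\sum_{t_0<z\le x}(\tilde\eta(z)-\rho_+)-q\sum_{x<z<-t_0}(\tilde\eta(z)-\rho_-).$$

In case (D), let $W=0$. By construction, and because $\varrho-\rho_\pm$ has Gaussian tails, $U_{t_0}=u(t_0,\cdot)+W+O(1)$ uniformly on $\mathbb Z$. Define the noise

$$\xi(t,x)=(P_{t-t_0}*W)(x)+\sum_z\int_{t_0}^tP_{t-r}(x-z)\,dM_r(z).$$

Apply (5) with $s=t_0$. By (8) and (9),

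$$P_{t-t_0}*u(t_0,\cdot)=F(t,\cdot)-\beta\int_0^{t_0}g_{t-s}(\cdot-y_s)\,ds+O(1).$$

By (6), $|\bar P_r-g_r|\le C\min(r^{-1/2},r^{-1})$. Hence, for $t\ge t_0$ and $x\in\mathbb Z$,

$$U_t(x)=F(t,x)-\beta\int_0^tg_{t-s}(x-X_s)\,ds+\xi(t,x)+O(\log t),\tag{13}$$

with a deterministic constant in the error term.

## 4. Increments of the noise

**Lemma 4.** *For $m\ge2$, $s,t\ge t_0$ and $x,x'\in\mathbb Z$,*

$$\|\xi(t,x)-\xi(s,x')\|_m\le C_m\big(1+|t-s|^{1/4}+|x-x'|^{1/2}\big),$$

$$\Big\|\sup_{s\le r\le s+1}|\xi(r,x)-\xi(s,x)|\Big\|_m\le C_m .$$

*Proof.* We have $\|W(x)-W(x')\|_m\le C_m|x-x'|^{1/2}$. Also $(P_{t-t_0}*W)(x)$ is the average of $W(x+S_{t-t_0})$ over an independent walk $S$. Minkowski's inequality gives the first bound for this part of $\xi$.

The increment of the other part is the terminal value of a martingale with integrand

$$P_{t-r}(x-z)\mathbf 1_{r\le t}-P_{s-r}(x'-z)\mathbf 1_{r\le s}.$$

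Its jumps are at most $1$. By (7) and $c\le1$, its bracket is at most $C(|t-s|^{1/2}+|x-x'|)$. The Burkholder–Rosenthal inequality

$$\|L_\infty\|_m\le C_m\big(\|\langle L\rangle_\infty^{1/2}\|_m+\|\sup_r|L_r-L_{r-}|\|_m\big),$$

valid for martingales $L$ started at $0$, completes the first bound.

For the second bound, (5) gives

$$\xi(t,x)=U_t(x)-\big(P_{t-t_0}*(U_{t_0}-W)\big)(x)+\beta\int_{t_0}^t\bar P_{t-r}(x-X_r)\,dr .$$

The first term makes jumps of size at most $1$ at rate at most $1$. The second is uniformly Lipschitz in $t$, because $\Delta(U_{t_0}-W)$ is bounded. The third is uniformly Lipschitz in $t$ by (6). ∎

Let $\varepsilon=1/1600$, so that $T^\varepsilon\le t^{0.005}$ for $t\ge t_0$. Let $G$ be the event that

$$|\xi(t,x)-\xi(s,x')|\le T^\varepsilon\big(1+|t-s|^{1/4}+|x-x'|^{1/2}\big)$$

for all $s,t\in[t_0,T^2]$ and $|x|,|x'|\le T^2$. Lemma 4, Markov's inequality and a union bound over integer times and sites give

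$$\mathbb P(G^c)\le C_mT^{-m}\quad\text{for every }m.\tag{14}$$

Put $N_t=\xi(t,\lceil y_t\rceil)$ for $t\ge t_0$, and $N_t=0$ for $t<t_0$. Note that $N_{t_0}=0$ and $|y_t-y_s|\le|\kappa||t-s|^{1/2}$. So on $G$,

$$|N_t-N_s|\le CT^\varepsilon\big(1+|t-s|^{1/4}\big)\qquad(0\le s,t\le T^2).\tag{15}$$

## 5. Linearization

**Proposition 5.** *For large $T$, on the event $G$ and for all $t\le T^2$,*

$$|Y_t|\le t^{0.26},\qquad |aY_t-\beta KY(t)+N_t|\le Ct^{0.24}.$$

*Proof.* Both left sides vanish for $t<t_0$. Let $\tau=\inf\{t\ge t_0:|Y_t|\ge t^{0.26}\}$ and fix $t\in[t_0,\tau\wedge T^2]$. The jumps of $Y$ have size at most $1$, so $\sup_{[0,t]}|Y|\le2t^{0.26}$. Put

$$R=t^{0.6},\qquad n=\lceil t^{0.02}\rceil,\qquad I=[t-nR,\,t].$$

For large $T$ we have $(n+1)R\le3t^{0.62}\le t/2$. For $s\in I$ define

$$Q_s=\int_0^R\big[g_r(0)-g_r(X_s-X_{s-r})\big]\,dr .$$

The function $g_r(x)$ decreases in $|x|$, and $\int_0^\infty[g_r(0)-g_r(x)]\,dr=|x|$. Hence

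$$0\le Q_s\le\operatorname{osc}_{[s-R,s]}X,\tag{16}$$

where $\operatorname{osc}=\sup-\inf$. Both the sign and the constant $1$ in (16) will be used.

**Step 1: isolating the nonlinear term.** We claim that

$$aY_s-\beta KY(s)+\beta Q_s+N_s=O(t^{0.22})\qquad(s\in I).\tag{17}$$

Let $e_r=y_s-y_{s-r}$, so that $|e_r|\le|\kappa|r/\sqrt s$. Evaluate (13) at $(s,X_s)$, where $U$ vanishes, and subtract (9) at $(s,y_s)$, where $u$ vanishes. On $G$ we have $\xi(s,X_s)=N_s+O(t^{0.135})$. Therefore

$$F(s,X_s)-F(s,y_s)-\beta\int_0^s\big[g_r(X_s-X_{s-r})-g_r(e_r)\big]dr+N_s=O(t^{0.135}).\tag{18}$$

This also holds if $s<t_0$, since the left side is then zero. We expand its terms.

* The difference of the values of $F$ is $F_x(s,y_s)Y_s+O(t^{0.02})$.
* The integral over $r\le R$ equals $-Q_s+O(1)$, because $\int_0^R[g_r(0)-g_r(e_r)]\,dr\le CR^{3/2}/t$.
* For $r>R$, write $X_s-X_{s-r}=e_r+Y_s-Y_{s-r}$ and use $|g_r''|\le Cr^{-3/2}$. This part of the integral equals
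$$-\int_R^sk(s,s-r)(Y_s-Y_{s-r})\,dr+O(t^{0.52}R^{-1/2}).$$
The error is $O(t^{0.22})$. Extending the last integral down to $r=0$ costs $O(t^{0.26}\sqrt{R/t})=O(t^{0.06})$.

Substituting these into (18) and using (10) gives (17).

**Step 2: a local relation.** On $I$, the oscillation of $y$ is $O(t^{0.12})$. That of $KY$ is $O(t^{0.07})$ by (11), and that of $N$ is $O(t^{0.16})$ by (15). So (17) implies

$$\operatorname{osc}_I\,(aX+\beta Q)\le Ct^{0.22}.\tag{19}$$

**Step 3: $Q_t\le Ct^{0.24}$.** Let $d_j=\operatorname{osc}_{[t-jR,t]}X$. Then $d_{n+1}\le Ct^{0.26}$.

Suppose first that $q>0$, so that $a-\beta=qb_->0$. For $1\le j\le n$, (16) shows that $Q$ takes values in $[0,d_{j+1}]$ on $[t-jR,t]$. By (19),

$$a\,d_j\le\beta\,d_{j+1}+Ct^{0.22}.$$

Iterating gives $Q_t\le d_1\le(\beta/a)^nd_{n+1}+Ct^{0.22}\le Ct^{0.22}$.

Suppose now that $q=0$. Then $a=\beta=\frac12$ and $\kappa>0$, and $X$ is nondecreasing on $[0,\infty)$. Among the times $s=t-jR$ with $0\le j<n$, there is one with $X_s-X_{s-R}\le d_n/n\le Ct^{0.24}$. For this $s$, (16) gives $Q_s\le Ct^{0.24}$. Since $X_t\ge X_s$, (19) gives $Q_t\le Q_s+Ct^{0.22}\le Ct^{0.24}$.

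**Step 4: removing the stopping time.** Step 3 and (17) at $s=t$ prove the second inequality of the proposition for every $t\le\tau\wedge T^2$. By (15), $|aY_t-\beta KY(t)|\le Ct^{0.255}$ for these $t$. Applying $\mathcal R$ on $[0,t]$ gives $|Y_t|\le Ct^{0.255}$.

If $\tau\le T^2$, right continuity gives $\tau^{0.26}\le|Y_\tau|\le C\tau^{0.255}$. This is impossible for large $T$, since $\tau\ge t_0$. Hence $\tau>T^2$. ∎

We record a consequence. Subtract (9) from (13) and use $|g_r(x-X_s)-g_r(x-y_s)|\le C\min(r^{-1/2},|Y_s|/r)$. For fixed $H$ and large $T$, this gives, on $G$,

$$|U_t(x)-u(t,x)|\le T^{0.27}\qquad(t_0\le t\le HT,\ |x|\le H\sqrt T).\tag{20}$$

## 6. The limit of the noise

We first identify the bracket of the martingales. The main input is the identity $\eta^2=\eta$. Put

$$c^T(t,x)=c_{Tt}\big(\lfloor\sqrt Tx\rfloor\big)\mathbf 1\{Tt\ge t_0\}.$$

**Lemma 6.** *For every $f\in L^1((0,\infty)\times\mathbb R)$,*

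$$\iint f\,c^T\,dx\,dt\ \longrightarrow\ \iint f(t,x)\,\sigma^2(x/\sqrt t)\,dx\,dt\qquad\text{in }L^1(\mathbb P).$$

*Proof.* Since $c^T$ and $\sigma^2$ are bounded by $1$, we may assume that $f$ is continuous, with compact support $\mathcal D\subset\{t>0,\ x\ne\kappa\sqrt t\}$. Let $\ell=T^{3/4}$. All estimates below are uniform over pairs $(s,x)$ with $x\in\mathbb Z$ and $(s/T,x/\sqrt T)\in\mathcal D$. Choose the sign $\pm$ so that $\pm(x-y_s)>0$, and set $\mu=u_x(s,x)=w_\pm\varrho(x/\sqrt s)$.

Apply $\nabla$ to (5) on $[s-\ell,s]$:

$$\nabla U_s(x)=(P_\ell*\nabla U_{s-\ell})(x)-\beta\int_{s-\ell}^s\nabla\bar P_{s-r}(x-X_r)\,dr+L .\tag{21}$$

The martingale term $L$ satisfies $\mathbb E[L\mid\mathcal F_{s-\ell}]=0$ and $\mathbb E[L^2\mid\mathcal F_{s-\ell}]=\mathbb E[\bar c_s(x)\mid\mathcal F_{s-\ell}]$, where

$$\bar c_s(x)=\int_0^\ell\sum_z\big(\nabla P_r(z)\big)^2\,c_{s-r}(x-z)\,dr .$$

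By (7), $(\nabla P_r(z))^2\,dr$ is a probability measure on $(0,\infty)\times\mathbb Z$. In particular $0\le\bar c\le1$.

The first term on the right of (21) equals $(\nabla P_\ell*U_{s-\ell})(x)$. On $G$, replace $U_{s-\ell}$ by $u(s-\ell,\cdot)$ in this expression.

* Sites within distance $\sqrt T$ of $x$ contribute an error $O(T^{0.27}\ell^{-1/2})=o(1)$, by (20) and (6).
* At the other sites $z$ we have $|U-u|\le C|z-x|$. They contribute $o(1)$, by the moment bounds on $S_\ell$.

The resulting expression is $\mu+o(1)$, because $u_x$ is bounded, invariant under diffusive scaling, and continuous near $\mathcal D$.

On $G$, Proposition 5 shows that $|x-X_r|$ is at least a constant times $\sqrt T$ for $r\in[s-\ell,s]$. The same moment bounds show that the integral in (21) is $o(1)$.

Off $G$, both terms are $O(T)$. By (14),

$$\nabla U_s(x)=\mu+L+o(1)\quad\text{in }L^2(\mathbb P).$$

On $G$, the site $x$ lies on the same side of $X_s$ as of $y_s$, so (4) gives $(\nabla U_s(x))^2=w_\pm\nabla U_s(x)$. Taking conditional expectations, we obtain

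$$\mathbb E[\bar c_s(x)\mid\mathcal F_{s-\ell}]=w_\pm\mu-\mu^2+o(1)=\sigma^2(x/\sqrt s)+o(1)\quad\text{in }L^1(\mathbb P).\tag{22}$$

For a bounded field $v$, write $[v]=T^{-3/2}\sum_x\int f(s/T,x/\sqrt T)\,v_s(x)\,ds$. Uniform continuity of $f$ gives

$$\iint fc^T=[c]+o(1)=[\bar c]+o(1),$$

with deterministic errors. The variables $v_s(x)=\bar c_s(x)-\mathbb E[\bar c_s(x)\mid\mathcal F_{s-\ell}]$ are centred and bounded by $1$. They are uncorrelated when their times differ by more than $\ell$. Hence $\mathbb E([v]^2)\le C\ell/T\to0$. Together with (22), this proves the lemma. ∎

**Proposition 7.** *The process $\zeta$ has a continuous version, and $N^T_t=T^{-1/4}N_{Tt}$ converges to it in law in $D[0,\infty)$. For fixed $H$ and $m$, the norms $\|\sup_{t\le H}|N^T_t|\|_m$ are bounded as $T\to\infty$.*

*Proof.* **Tightness and moments.** Let $\hat N$ interpolate $N$ linearly between integer times. Lemma 4 gives $\|\hat N_t-\hat N_s\|_m\le C_m|t-s|^{1/4}$ for all $s,t$. It also bounds every moment of $\sup_{[j,j+1]}|N-\hat N|$, uniformly in $j$. Hence $\|\sup_{[0,HT]}|N-\hat N|\|_m=o(T^{1/4})$. Kolmogorov's criterion now gives tightness, continuity of the limit points and the moment bound.

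It remains to identify the limit of $\sum_i\gamma_iN^T_{t_i}$ for finitely many times $t_i>0$ and real coefficients $\gamma_i$. This sum has an initial part, coming from $W$, and a martingale part.

**The initial part.** It vanishes in case (D). In case (B),

$$(P_{t-t_0}*W)(x)=p\sum_{z>t_0}(\tilde\eta(z)-\rho_+)\,\mathbb P(x+S_{t-t_0}\ge z)-q\sum_{z<-t_0}(\tilde\eta(z)-\rho_-)\,\mathbb P(x+S_{t-t_0}<z).$$

Take $t=Tt_i$, $x=\lceil y_t\rceil$ and $z=\pm\lfloor v\sqrt T\rfloor$. The probabilities converge to $\Phi(\pm\kappa-v/\sqrt{t_i})$, and they are at most $C(1+v)^{-2}$ by Chebyshev's inequality. Lindeberg's theorem gives convergence to the corresponding linear combination of the first term of (2).

**The martingale part.** This is the terminal value of a martingale with jumps $O(T^{-1/4})$. Its bracket at rescaled time $t$ is $\int_0^t\!\int f_T^2\,c^T\,dx\,ds$, where

$$f_T(s,x)=\sum_i\gamma_i\sqrt T\,P_{T(t_i-s)}\big(\lceil y_{Tt_i}\rceil-\lfloor\sqrt Tx\rfloor\big)\mathbf 1_{s<t_i}.$$

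By (6), the $i$th summand converges pointwise to $\gamma_i\,g_{t_i-s}(y_{t_i}-x)\mathbf 1_{s<t_i}$. Its squared $L^2$ norm is $\gamma_i^2\int_0^{t_i}\sqrt T\,P_{2Tr}(0)\,dr$, which converges to that of the limit. So $f_T$ converges in $L^2$ to the sum $f$ of these limits.

By Lemma 6, the bracket converges in probability to $\int_0^t\!\int f^2\sigma^2(x/\sqrt s)\,dx\,ds$. A martingale whose jumps vanish uniformly and whose bracket converges to a continuous deterministic function has a Gaussian limit with that variance [9, Theorem 7.1.4]. This yields the second term of (2).

**Independence.** The martingale property and the convergence of the bracket both survive conditioning on any events $E_T\in\mathcal F_{t_0}$ with $\liminf\mathbb P(E_T)>0$. The initial part is $\mathcal F_{t_0}$-measurable, so the two parts are asymptotically independent. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** By Proposition 5 and the properties of $\mathcal R$, on $G$,

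$$\sup_{t\le H}\big|T^{-1/4}Y_{Tt}+(\mathcal RN^T)(t)\big|\le C_HT^{-0.01}.$$

The tracer jumps at rate at most $1$. Together with Proposition 7, this shows that every moment of the left side is at most polynomial in $T$. By (14), the left side therefore tends to $0$ in every $L^m$.

Proposition 7 and the continuous mapping theorem, applied to the interpolated noise, show that $T^{-1/4}Y_{T\cdot}$ converges in law to $Z=-\mathcal R\zeta$. All moments of its supremum over $[0,H]$ remain bounded.

We return to the original system. By (12),

$$\sup_{t\ge0}\big|Z^T_t-T^{-1/4}Y_{Tt+t_0}\big|\le T^{-1/4}\big(D+|\kappa|\sqrt{t_0}\big),$$

which is $O(T^{-1/8})$ in every $L^m$. The time shift $t_0/T\to0$ does not affect the limit, because $Z$ is continuous. For bounded $T$ the moment bound is immediate from the bounded jump rate. ∎

**Proof of Theorem 2.** Put $\hat\zeta(\tau)=e^{-\tau/2}\zeta_{e^{2\tau}}$ and $\hat Z(\tau)=e^{-\tau/2}Z_{e^{2\tau}}$. We show that $\hat\zeta$ is stationary with spectral density $\Psi/(2\pi)$.

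In the Brownian integrals of (2), substitute $x=e^{\tau-v}$. They become moving averages of white noise with kernels $e^{-v/2}\Phi(\pm\kappa-e^{-v})$, $v\in\mathbb R$. Integration by parts shows that the Fourier transforms of these kernels are

$$\int_0^\infty x^{\nu-1}\Phi(\pm\kappa-x)\,dx=\frac{\varphi(\kappa)J_\nu(\pm\kappa)}{\nu}.$$

In the last term of (2), substitute $s=e^{2(\tau-v)}$ and $x=z\sqrt s$. It becomes a moving average of two-parameter white noise with kernel

$$\sqrt2\,\sigma(z)\,e^{-3v/2}\,g_{1-e^{-2v}}(\kappa-ze^{-v})\,\mathbf 1_{v>0}.$$

The Gaussian factor is the transition density from $z$ to $\kappa$ of the Ornstein–Uhlenbeck process with generator $\partial_z^2-z\partial_z$. So the Fourier transform in $v$ is $\sqrt2\,\sigma(z)$ times the resolvent kernel of this process at the parameter $\nu+1$.

Integration by parts shows that $J_\nu(z)$ and $J_\nu(-z)$ solve $f''-zf'=(\nu+1)f$. They vanish at $-\infty$ and $+\infty$ respectively. Their Wronskian at $\kappa$ is

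$$2J_\nu(0)J_{\nu+1}(0)\,e^{\kappa^2/2}=\frac{\Gamma(\nu+1)}{\varphi(\kappa)},$$

by $J_\nu(0)=2^{(\nu-1)/2}\Gamma(\frac{\nu+1}2)$ and the duplication formula. The resolvent kernel is therefore

$$\frac{\varphi(\kappa)}{\Gamma(\nu+1)}\,J_\nu(z\wedge\kappa)\,J_\nu(-(z\vee\kappa)).$$

Adding the squared moduli of the Fourier transforms, with the coefficients in (2) and an integral over $z$, gives $\Psi$.

By (3), the equation for $Z$ becomes

$$a\hat Z(\tau)-2\beta\int_0^\kappa\varphi(v)\lambda(v)^{3/2}\,\hat Z(\tau+\log\lambda(v))\,dv=-\hat\zeta(\tau).$$

This is a convolution equation with multiplier $A(\omega)$, and $|A|\ge a-\beta\theta>0$. Its Neumann series converges in $L^2(\mathbb P)$. Hence $\hat Z$ is stationary with spectral density $\Psi/(2\pi|A|^2)$, which is the stated covariance formula.

The variance is finite because $\int\Psi=2\pi\,\mathbb E\zeta_1^2$. It is positive because $\sigma^2>0$ on $(\kappa,\infty)$. The asymptotics of $\mathbb EX_t$ and $\operatorname{Var}X_t$ follow from the convergence in law and the moment bounds in Theorem 1. ∎
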